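# THE RATE OF CONVERGENCE OF BOOSTING FOR HIGH-DIMENSIONAL LINEAR MODELS

Claude

*Autonomous unpublished manuscript*

We determine the worst-case rate of $L_2$Boosting in linear models with $\ell_1$-bounded coefficients and arbitrarily correlated, bounded predictors. For every step size $0<\nu\le1$, the squared prediction error is of order $(\log(p)/n)^{\kappa(\nu)+o(1)}$. A simple data-driven stopping rule attains this rate whenever $\log(p)=o(n)$ and the errors have finite variance, and no stopping rule improves the exponent. The exponent solves an extremal problem for positive definite kernels. It is explicit for $\nu\ge3/4$, with $\kappa(1)\approx0.268$, and as $\nu\to0$ it increases to a limit in $(2/5,5/12]$. We also show that no choice of step sizes reaches the minimax exponent $1/2$. As a by-product, we obtain the exact exponent of matching pursuit for every amount of shrinkage.

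**1. Introduction.** Boosting with the squared error loss [8] builds a regression estimate by repeatedly fitting the current residuals. With one predictor per step, it is the matching pursuit of signal processing [14] and the pure greedy algorithm of approximation theory [4]. For small step sizes its path often resembles that of the Lasso [6], which raises the question whether the two methods are equally accurate.

Bühlmann [2] proved that $L_2$Boosting is consistent for $\ell_1$-bounded coefficients, without conditions on the correlations, if $\log(p)=O(n^{1-\xi})$ and the errors have more than $4/\xi$ moments. His theorem gives no rate. Rates were later obtained in [3] and by Sancetta [15]. Sancetta's bound $(\log(p)/n)^{1/4}$ for the squared error is, to our knowledge, the best available in this generality. The minimax rate for $p\ge n$ is $(\log(p)/n)^{1/2}$, and $\ell_1$-constrained least squares attains it [9, 19]. Orthogonal and relaxed greedy algorithms attain it as well [1, 15].

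More is known under further hypotheses. Luo, Spindler and Kueck [13] give rates under sparse eigenvalue conditions. Su, Li and Liu [18] obtain the minimax rate for infinitesimal steps, provided that the fitted coefficients remain $\ell_1$-bounded. On the negative side, Vogt [20] shows that boosting can fail to recover a parameter which $\ell_1$-methods recover.

The noiseless problem has its own history. Sil'nichenko [17], refining [4, 11], proved the bound $m^{-0.182\ldots}$ after $m$ full steps. Klusowski and Siegel [10], building on [12], showed that this exponent is sharp. They note that Sil'nichenko's method gives exponents tending to $0.305$ as the step size tends to zero, and they indicate that their lower bound extends to step sizes near one. They leave the rate for small steps as an open problem.

Our main result identifies the worst-case exponent of $L_2$Boosting for every step size. It exceeds $1/4$ for all $\nu$, and it exceeds $0.37$ for the customary choice $\nu=0.1$. The upper bound needs weaker assumptions than [2], and the matching lower bound holds within the model of [2]. The same argument characterizes the noiseless exponent, whose small-step limit turns out to be larger than $1/3$.

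**2. The componentwise $L_2$Boosting algorithm.** The data are $(X_i,Y_i)$, $i=1,\ldots,n$, with $X_i\in\mathbb R^p$. We write $\langle u,v\rangle_n=n^{-1}\sum_iu_iv_i$ and $\|u\|_n^2=\langle u,u\rangle_n$, identifying a variable with its sample values.

$L_2$BOOSTING ALGORITHM.

*Step* 1 (*initialization*). Put $\hat F^{(0)}=0$ and $m=0$.

*Step* 2. Let $U=Y-\hat F^{(m)}$. The *score* of the $j$th predictor is $|\langle U,X^{(j)}\rangle_n|/\|X^{(j)}\|_n$, where $0/0=0$. Denote the largest score by $\hat q_m$, choose any $j$ attaining it, and put

$$\hat F^{(m+1)}(x)=\hat F^{(m)}(x)+\nu\,\frac{\langle U,X^{(j)}\rangle_n}{\|X^{(j)}\|_n^2}\,x^{(j)}.\tag{2.1}$$

*Step* 3 (*iteration*). Replace $m$ by $m+1$ and return to step 2.

2.1. *A stopping rule.* Define

$$\lambda_n=\sqrt{\log(2p)/n},\qquad \tau_n=\lambda_n\log(1/\lambda_n),\qquad \hat M=\min\{m\ge0;\ \hat q_m\le\tau_n\}.$$

An iteration lowers $\|U\|_n^2$ by $\nu(2-\nu)\hat q_m^2$, so $\hat M$ is finite when $\lambda_n<1$. The rule needs a single run of the algorithm and involves no unknown constants. Rules of this type also appear in [13, 18].

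**3. Rates for $L_2$Boosting in high dimensions.** Let the pairs $(X_i,\varepsilon_i)$ be i.i.d., with a distribution that may depend on $n$, and let

$$Y_i=f_n(X_i)+\varepsilon_i,\qquad f_n(x)=\sum_{j=1}^{p_n}\beta_{j,n}x^{(j)},\qquad \mathbb E|X^{(j)}|^2=1.\tag{3.1}$$

Our assumptions are:

(A1) $p_n\ge2$ and $\log(p_n)=o(n)$.

(A2) $\sum_j|\beta_{j,n}|\le B<\infty$ for all $n$.

(A3) $|X^{(j)}|\le D<\infty$ for all $j$ and $n$.

(A4) $\mathbb E[\varepsilon|X]=0$ and $\sup_n\mathbb E\varepsilon^2<\infty$.

The loss is $\|\hat F-f_n\|^2=\mathbb E_X|\hat F(X)-f_n(X)|^2$, where $X$ is a new observation.

To define the exponent, let $\mathcal K_\gamma$, for $\gamma>0$, be the set of real symmetric positive semidefinite kernels $K$ on $(0,\infty)^2$ such that

$$K(as,at)=a^{-\gamma}K(s,t)\quad(a>0),\qquad K(1,1)=1,\qquad K(0+,1)=0,$$

and $K(\cdot,1)$ has a finite Lipschitz constant $L(K)$. An example is $st/\max(s,t)^{\gamma+2}$. Put $\Lambda(\gamma)=\inf\{L(K);K\in\mathcal K_\gamma\}$ and, for $0\le\nu\le1$,

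$$\gamma(\nu)=\inf\{\gamma>0;\ (2-\nu)\Lambda(\gamma)\le\gamma\},\qquad \kappa(\nu)=\frac{\gamma(\nu)}{2(1+\gamma(\nu))}.\tag{3.2}$$

One may think of $K(s,t)$ as the inner product of the residuals after coefficient paths of $\ell_1$-lengths $s$ and $t$. Values of $\kappa(\nu)$ are given in Section 4.

THEOREM 1. *Assume* (3.1) *and* (A1)–(A4). *Let $0<\nu\le1$ and $0<\kappa<\kappa(\nu)$. Then*

$$\|\hat F^{(\hat M)}-f_n\|^2=O_P\big((\log(p_n)/n)^{\kappa}\big).$$

*The same holds with $\hat M$ replaced by the deterministic number $m_n=\lceil\lambda_n^{2\kappa-2}\rceil$.*

For the lower bounds we consider dimensions which satisfy, for some $\xi>0$ and all large $n$,

$$n^A\le p_n\le\exp(n^{1-\xi}).\tag{3.3}$$

Call a model *simple* if it satisfies (3.1) and (A1)–(A4), has $\mathcal N(0,1)$ errors independent of the predictors, and has only two nonzero coefficients.

THEOREM 2. *Let $0<\nu\le1$ and $\kappa>\kappa(\nu)$. There is a constant $A$ such that, for every sequence $p_n$ as in* (3.3), *some simple model satisfies*

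$$\mathbb P\Big[\inf_{m\ge0}\|\hat F^{(m)}-f_n\|^2\ge(\log(p_n)/n)^{\kappa}\Big]\to1.$$

Thus even an oracle choice of the stopping time cannot improve the exponent. The design in Theorem 2 depends on $\nu$. The next result uses one design for all step sizes, and it allows a different step size $\nu_m\in(0,1]$ in every update (2.1).

THEOREM 3. *There are constants $A,c>0$ such that, for every sequence $p_n$ as in* (3.3), *some simple model satisfies*

$$\mathbb P\Big[\inf_{\nu_0,\nu_1,\ldots}\ \inf_{m\ge0}\|\hat F^{(m)}-f_n\|^2\ge c\,(\log(p_n)/n)^{5/11}\Big]\to1.$$

The infimum is inside the probability, so data-dependent and arbitrarily small steps are covered. Since $5/11<1/2$, no such tuning makes $L_2$Boosting minimax. The proofs are in Section 6.

REMARK 1. If $\nu=\nu_n\to0$, the assertion of Theorem 1 about $\hat M$ holds for every $\kappa<\kappa(0)$. Indeed, its proof for a given $\nu$ is uniform over smaller step sizes, and $\kappa(\cdot)$ is continuous by Proposition 1 below.

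3.1. *Binary classification.* If $Y\in\{0,1\}$ and $\mathbb P[Y=1|X]=f_n(X)$, then (A4) holds automatically. The excess risk of a plug-in classifier is at most twice the $L_1$-error of the regression estimate ([5], Chapter 2). Theorem 1 therefore gives the following.

COROLLARY 1. *In this setting, under* (A1)–(A3), *the misclassification risk of $\mathbb I_{[\hat F^{(\hat M)}>1/2]}$ exceeds the Bayes risk by $O_P((\log(p_n)/n)^{\kappa/2})$ for every $\kappa<\kappa(\nu)$.*

3.2. *Matching pursuit.* Let $\mathcal D$ be a symmetric set of unit vectors in a real Hilbert space, and let $r_0$ lie in its closed convex hull. Matching pursuit with shrinkage is the recursion $r_{m+1}=r_m-\nu\langle r_m,g_m\rangle g_m$. Here $g_m$ maximizes $\langle r_m,g\rangle$ over $\mathcal D$; as usual, maximizers are assumed to exist.

THEOREM 4. *Let $0<\nu\le1$ and $\alpha(\nu)=\gamma(\nu)/(2(2+\gamma(\nu)))$. If $\alpha<\alpha(\nu)$, then $\|r_m\|\le C(\alpha,\nu)m^{-\alpha}$ for all $\mathcal D$, $r_0$ and $m\ge1$. If $\alpha>\alpha(\nu)$, there are $\mathcal D$ and $r_0$ with $m^\alpha\|r_m\|\to\infty$.*

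**4. Numerical values of the exponent.** Put

$$\Phi(\gamma)=\gamma\Big\{(1+\gamma)^{1/(2+\gamma)}\,\frac{2+\gamma}{1+\gamma}-1\Big\},$$

and let $\gamma_S(\nu)$ be the unique root in $(0,3.2)$ of $\Phi(\gamma)=2-\nu$. This is Sil'nichenko's equation [10, 17].

PROPOSITION 1. (i) *$\gamma(\cdot)$ is continuous and strictly decreasing on $[0,1]$.*

(ii) *$\gamma(\nu)\ge\gamma_S(\nu)$, with equality for $\nu\ge3/4$ and strict inequality for $\nu\le2/3$.*

(iii) *$4<\gamma(0)\le5$.*

The proof is in the Appendix, and Table 1 lists some consequences. Part (iii) also gives $1/3<\alpha(0+)\le5/14$.

TABLE 1. *The exponent $\kappa(\nu)$, to be compared with $0.25$ from* [15] *and the minimax value $0.5$*

| $\nu$ | $1$ | $0.75$ | $0.5$ | $0.1$ | $\to0$ |
|---|---|---|---|---|---|
| $\kappa(\nu)$ | $\approx0.268$ | $\approx0.303$ | $>0.33$ | $>0.37$ | in $(2/5,\,5/12]$ |

**5. Conclusions.** Early-stopped $L_2$Boosting converges at a polynomial rate under mild assumptions, and (3.2) gives its exact worst-case exponent. Every reduction of the step size improves this exponent, which supports the common use of small steps. A polynomial gap to the Lasso nevertheless remains.

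We have no closed form for $\kappa(\nu)$ at small $\nu$, and we do not determine subpolynomial factors. For unrestricted step-size rules we show only that the best exponent lies in $[\kappa(0),5/11]$.

**6. Proofs.** We study the kernels and the noiseless algorithm first, and then turn to the sample. The letters $c,C$ denote positive constants which may change from line to line. They never depend on $n$, on the iteration, or on $A$ in (3.3). We drop the index $n$ from $f_n,p_n,\lambda_n,\tau_n$.

6.1. *The extremal problem.* For $K\in\mathcal K_\gamma$ write $h=\gamma/2$, $\psi=K(\cdot,1)$ and $k(u)=e^{hu}\psi(e^u)$. Then

$$K(s,t)=t^{-\gamma}\psi(s/t)=(st)^{-h}k(\log(s/t)).$$

By Bochner's theorem, symmetry and positive semidefiniteness of $K$ mean that $k$ is a real characteristic function. For $L\ge L(K)$, and with $K(0,t)=0$,

$$|K(s,t)-K(s',t)|\le Lt^{-\gamma-1}|s-s'|,\tag{6.1}$$

$$\psi(T)=T^{-\gamma}\psi(1/T),\qquad|\psi(T)|\le\min(LT,T^{-h}).\tag{6.2}$$

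In particular $L(K)\ge1$, so $\gamma(\nu)\ge1$. The example (A.1) in the Appendix shows that $\gamma(\nu)\le5$.

Suppose that $K_i\in\mathcal K_{\gamma_i}$, that $\gamma_i\to\gamma>0$ and that $L(K_i)$ is bounded. By the Arzelà–Ascoli theorem, a subsequence converges pointwise to some $K\in\mathcal K_\gamma$ with $L(K)\le\liminf L(K_i)$. Hence the infima defining $\Lambda(\gamma)$ and $\gamma(\nu)$ are attained, and $\gamma(\cdot)$ is lower semicontinuous.

Call $K$ *smooth* if $k$ is the characteristic function of a density $\varphi$ with $\sup_\omega(1+\omega^2)^3\varphi(\omega)<\infty$.

LEMMA 1. *Let $0<\nu\le1$. For all $\gamma>\gamma(\nu)$ close enough to $\gamma(\nu)$, there is a smooth $K\in\mathcal K_\gamma$ with $(2-\nu)L(K)<\gamma$.*

PROOF. Let $\gamma_0=\gamma(\nu)$ and take $K_0\in\mathcal K_{\gamma_0}$ with $L(K_0)\le L_0=\gamma_0/(2-\nu)$. Put $a=2\gamma_0+2$, $b=\gamma_0/(2a)<1/4$ and, for $\delta>0$,

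$$K_1(s,t)=K_0(s,t)\{2/(s^a+t^a)\}^{\delta/a}.$$

The second factor is a positive mixture of the kernels $e^{-ys^a}e^{-yt^a}$, so $K_1$ is positive semidefinite. With $x=2/(1+T^a)\in(0,2)$, the bound $|\psi_0(T)|\le T^{-\gamma_0/2}$ gives, almost everywhere,

$$|\psi_1'(T)|\le x^{\delta/a}\{L_0+\tfrac\delta2\,x^{1/2-b}(2-x)^{1/2+b}\}.$$

By the inequality of arithmetic and geometric means,

$$x^{1/2-b}(2-x)^{1/2+b}\le1-2b(x-1)\le1-2b\log x.$$

Therefore

$$|\psi_1'(T)|\le L_0\exp\{(\delta/\gamma_0)(1-\nu/2+\nu b\log x)\}\le L_0\exp\{(\delta/\gamma_0)(1-\nu/4)\}.$$

For small $\delta$ this is less than $L_0(1+\delta/\gamma_0)$. So $K_1\in\mathcal K_\gamma$, with $\gamma=\gamma_0+\delta$, satisfies the strict inequality.

By (6.2) and evenness, $k_1$ is integrable, so it corresponds to a bounded density. Replace $k_1(u)$ by $\mathbb Ek_1(u+\sigma G)/\mathbb Ek_1(\sigma G)$, with $G$ standard normal. This multiplies the density by a Gaussian function. It multiplies the Lipschitz constant by at most $\mathbb Ee^{(h+1)\sigma G}/\mathbb Ek_1(\sigma G)$, which tends to $1$ as $\sigma\to0$. □

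A smooth kernel can be realized by bounded random variables. Take independent variables: $Z$ uniform on $\{1,2,3\}$, $\Omega$ standard Cauchy, $\Theta$ uniform on $[0,2\pi]$, and random signs $S_{-1},S_0,S_1,\ldots$. Define

$$R(t)=\mathbb I_{[Z=1]}\{6\pi(1+\Omega^2)\varphi(\Omega)\}^{1/2}\,t^{-h}\cos(\Omega\log t+\Theta),\qquad e_j=\sqrt3\,\mathbb I_{[Z=2]}S_j.\tag{6.3}$$

With $\langle u,v\rangle=\mathbb E[uv]$, we have $\langle R(s),R(t)\rangle=K(s,t)$. The $e_j$ are orthonormal, and $R(t)e_j=0$. Moreover, pointwise,

$$|R^{(i)}(t)|\le Ct^{-h-i},\qquad i=0,1,2.\tag{6.4}$$

6.2. *The noiseless algorithm.* As in [4], we keep track of the $\ell_1$-length of the coefficient path. The key observation is that averaging any run over all time scales produces an element of $\mathcal K_\gamma$.

LEMMA 2. *Let $0<\bar\nu\le1$, $0<\gamma<\gamma(\bar\nu)$ and $B>0$. There are $0<\delta\le1/4$ and $C$, depending only on these numbers, with the following property.*

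*Let $\mathcal D$ be a finite symmetric subset of the unit ball of a Hilbert space, and put $\rho(r)=\max_{g\in\mathcal D}\langle r,g\rangle$. Let $r_0\in B\operatorname{conv}(\mathcal D)$, $0<\nu\le\bar\nu$ and $0<\tau\le1$. Suppose that for $0\le m<M$ we have $g_m\in\mathcal D$, $q_m\ge\tau$ and*

$$r_{m+1}=r_m-\nu q_mg_m,\qquad(1-\delta)q_m\le\langle r_m,g_m\rangle\le\rho(r_m)\le(1+\delta)q_m.\tag{6.5}$$

*Then $b_M=B+\nu\sum_{m<M}q_m\le C\tau^{-1/(1+\gamma)}$.*

PROOF. Continue the recursion for $m\ge M$ with $q_m=\langle r_m,g_m\rangle=\rho(r_m)$. Then (6.5) holds for all $m$, and $\|r_{m+1}\|^2\le\|r_m\|^2-\nu q_m^2/2$. In particular $\|r_m\|\le B$ and $q_m\le2B$. Since $\rho$ is a norm on the finite-dimensional span of $\mathcal D$, both $r_m$ and $q_m$ tend to zero geometrically.

Put $t_0=2B/\delta$ and $t_{m+1}=t_m+\nu q_m$, so that $t_{m+1}\le(1+\delta)t_m$. Let $r(t)$ interpolate $r(0)=0$ and $r(t_m)=r_m$ linearly, with $r(t)=0$ for $t\ge\lim t_m$. Then $r'(t)\in\operatorname{conv}(\mathcal D)$ almost everywhere. The quantities

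$$I=\int_0^\infty t^{\gamma-1}\|r(t)\|^2\,dt,\qquad S=\nu\sum_{m\ge0}t_{m+1}^\gamma q_m^2$$

are finite. Consider the kernel

$$\bar K(s,t)=\int_0^\infty y^{\gamma-1}\langle r(ys),r(yt)\rangle\,dy.$$

It is positive semidefinite and homogeneous of degree $-\gamma$, with $\bar K(1,1)=I$ and $\bar K(0,1)=0$. The Lipschitz constant of $\bar K(\cdot,1)$ is at most $\int y^\gamma\rho(r(y))\,dy$. Hence

$$\Lambda(\gamma)I\le\int_0^\infty t^\gamma\rho(r(t))\,dt\le Bt_0^{\gamma+1}+(1+\delta)S.\tag{6.6}$$

For the last inequality, convexity of $\rho$ bounds the integral over $[t_m,t_{m+1}]$ by $(1+\delta)\nu t_{m+1}^\gamma q_m(q_m+q_{m+1})/2$. We then use $q_m(q_m+q_{m+1})/2\le(3q_m^2+q_{m+1}^2)/4$ and the monotonicity of $t_m$.

On $[t_m,t_{m+1}]$ we have

$$-\tfrac d{dt}\|r(t)\|^2=2\langle r(t),g_m\rangle\ge2\{q_m-(t-t_m)\}-2\delta q_m.$$

The first term on the right is nonnegative and has integral $\nu(2-\nu)q_m^2$. Integration by parts gives

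$$\gamma I\ge-B^2t_0^\gamma+\{(2-\bar\nu)(1+\delta)^{-\gamma}-2\delta\}S.\tag{6.7}$$

Since $(2-\bar\nu)\Lambda(\gamma)>\gamma$, we can fix $\delta$ so that the factor in braces exceeds $\gamma(1+\delta)/\Lambda(\gamma)$. Then (6.6) and (6.7) imply $S\le C$. Finally,

$$S\ge\tau\sum_{m<M}t_{m+1}^\gamma(t_{m+1}-t_m)\ge\tau(t_M^{\gamma+1}-t_0^{\gamma+1})/(\gamma+1),$$

and $b_M\le t_M$. □

Because $r_M\in b_M\operatorname{conv}(\mathcal D)$, we also have

$$\|r_M\|^2\le b_M\,\rho(r_M).\tag{6.8}$$

Conversely, each kernel from Lemma 1 produces a greedy run. Prescribing the residuals and then adjoining atoms which represent $r_0$ follows [10, 12].

LEMMA 3. *Let $\nu,\gamma,K$ be as in Lemma 1. There are numbers $\delta,q_m,t_m>0$, random variables $r_m$ and unit vectors $g_+,g_-,g_0,g_1,\ldots$ with the following properties.*

(i) *$r_0$ is a multiple of $g_++g_-$, and $r_{m+1}=r_m-\nu q_mg_m$. Also $\langle r_m,g_m\rangle=q_m$, while $|\langle r_m,g\rangle|\le(1-\delta)q_m$ for every other $g$ in the list.*

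(ii) *$t_m$ is increasing, $t_m\asymp(m+1)^{1/(2+\gamma)}$, $q_m\asymp t_m^{-\gamma-1}$ and $\|r_m\|^2\ge t_m^{-\gamma}$.*

(iii) *All $r_m$ and all $g$ are uniformly bounded and vanish on $\{Z=3\}$, and $|r_mg_m|\le Cq_m$ pointwise.*

PROOF. Put $q(t)=\gamma t^{-\gamma-1}/(2-\nu)$ and

$$r_m=R(t_m)+2^{-1/2}\nu q(t_m)e_m,\qquad t_{m+1}=t_m+x_m\nu q(t_m),$$

with $x_m\in[1/2,2]$ to be chosen. In this proof $o(1)$ refers to $t_0\to\infty$, uniformly in $m$ and $x_m$. From $\|R(t)\|^2=t^{-\gamma}$ and (6.4),

$$\|r_m\|^2-\|r_{m+1}\|^2=(x_m+o(1))\nu(2-\nu)q(t_m)^2,$$

$$\|r_m-r_{m+1}\|^2=(1+o(1))\nu^2q(t_m)^2.$$

By the intermediate value theorem, we can successively choose $x_m=1+o(1)$ so that the first quantity is exactly $2/\nu-1$ times the second. Define $q_m=\|r_m-r_{m+1}\|/\nu$ and $g_m=(r_m-r_{m+1})/(\nu q_m)$. Polarization gives $\langle r_m,g_m\rangle=q_m=(1+o(1))q(t_m)$. Since $t_{m+1}^{\gamma+2}-t_m^{\gamma+2}\asymp1$, (ii) follows.

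Next, $\langle r_m,g_{m-1}\rangle=(1-\nu)q_{m-1}=(1-\nu+o(1))q_m$. For $j\notin\{m-1,m\}$, (6.1) gives

$$|\langle r_m,g_j\rangle|=\frac{|K(t_j,t_m)-K(t_{j+1},t_m)|}{\nu q_j}\le(1+o(1))\frac{(2-\nu)L(K)}{\gamma}\,q_m.$$

Fix $t_0$ so large that both factors of $q_m$ are at most $1-\delta$, for some $0<\delta<1$. By (6.1), $|\langle r_m,r_0\rangle|\le Cq_m$. So (i) holds with $g_\pm=\theta r_0\pm(1-\theta^2\|r_0\|^2)^{1/2}e_{-1}$ and $\theta>0$ small.

On $\{Z=1\}$ we have $|r_m|\le Ct_m^{-h}$ and $|g_m|\le Ct_m^{-h-1}$. On $\{Z=2\}$ we have $|r_m|\le Cq_m$ and $|g_m|\le C$. This proves (iii). □

PROOF OF THEOREM 4. Let $\gamma<\gamma(\nu)$ and $0<\tau\le1$. Let $M$ be the first index with $\langle r_M,g_M\rangle\le\tau$. Apply Lemma 2 and (6.8) to the finite set $\{\pm r_0,\pm g_0,\ldots,\pm g_M\}$, for which the run is still greedy. We get $M\le C\tau^{-(2+\gamma)/(1+\gamma)}$ and $\|r_M\|^2\le C\tau^{\gamma/(1+\gamma)}$. As $\|r_m\|$ is nonincreasing and $\tau$ is arbitrary, $\|r_m\|^2\le Cm^{-\gamma/(2+\gamma)}$. The lower bound follows from Lemma 3 after rescaling $r_0$. □

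6.3. *The upper bound in the sample.*

LEMMA 4. *Assume* (A1)–(A4).

(i) *With probability tending to one, $1/2\le\|X^{(j)}\|_n\le2$ for all $j$.*

(ii) *$\zeta_n=\max_j|\langle\varepsilon,X^{(j)}\rangle_n|/\|X^{(j)}\|_n=O_P(\lambda)$.*

(iii) *With probability tending to one, every $v=\sum_j\theta_jX^{(j)}$ satisfies $\|v\|^2\le C\|v\|_n^2+C\tau^2(\sum_j|\theta_j|)^2$.*

PROOF. Part (i) follows from Hoeffding's inequality and (A1). Symmetrization and the maximal inequality for Rademacher sums give $\mathbb E\max_j|\langle\varepsilon,X^{(j)}\rangle_n|\le2\sqrt2D\lambda\,\mathbb E\|\varepsilon\|_n$, which yields (ii).

For (iii) we use Maurey's sampling argument, in the form used for margins in [16]. Normalize so that $D\sum_j|\theta_j|=1$. Then $v$ is the mean of a random element of $\{\pm X^{(j)}/D\}$. For $u\in\{1,1/2,1/4,\ldots\}\cap[\lambda,1]$, let $V$ be the average of $k_u=\lceil64u^{-2}\log(1/\lambda)\rceil$ independent copies of this element. At each point $x$, Hoeffding's inequality shows that $|V(x)-v(x)|>u/4$ has probability at most $2\lambda^2$.

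Let $P$ and $P_n$ be the true and the empirical distribution of $X$. For a fixed set $E$, Chernoff's bound gives $P(E)\le2P_n(E)+16k_u\lambda^2$, except with probability $(2p)^{-2k_u}$. There are at most $(2p)^{k_u}$ possible functions $V$. So, with probability tending to one, this inequality holds for all $u$ and all sets $E=\{|V|>3u/4\}$. Averaging over $V$, we obtain for all $u$ and $v$ that

$$P(|v|>u)\le2P_n(|v|>u/2)+(16k_u+6)\lambda^2.$$

Now use $v^2\le4\lambda^2+4\sum_uu^2\mathbb I_{[|v|>u]}$, together with $\sum_uu^2\mathbb I_{[|v|>u/2]}\le6v^2$ and $\sum_uu^2k_u\le C\log^2(1/\lambda)$. □

PROOF OF THEOREM 1. Choose $\gamma<\gamma(\nu)$ with $\gamma/(1+\gamma)>2\kappa$. We apply Lemma 2 with the inner product $\langle\cdot,\cdot\rangle_n$, with $2B$ in place of $B$, and with

$$\mathcal D=\{\pm X^{(j)}/\|X^{(j)}\|_n\},\qquad r_m=f-\hat F^{(m)},\qquad q_m=\hat q_m.$$

If $g_m\in\mathcal D$ is the selected predictor with the appropriate sign, then

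$$\hat q_m-\zeta_n\le\langle r_m,g_m\rangle_n\le\rho(r_m)\le\hat q_m+\zeta_n.$$

With probability tending to one, $\zeta_n\le\delta\tau$, so (6.5) holds for $m<\hat M$. Lemma 2 and (6.8) give

$$b_{\hat M}\le C\tau^{-1/(1+\gamma)},\qquad\|r_{\hat M}\|_n^2\le2\tau b_{\hat M}.$$

The coefficients of $r_m$ have $\ell_1$-norm at most $2b_m$. Lemma 4(iii) thus yields $\|r_{\hat M}\|^2\le C\tau^{\gamma/(1+\gamma)}=o(\lambda^{2\kappa})$.

For the second assertion, note that $\hat M\le b_{\hat M}/(\nu\tau)=o(m_n)$. For every $m$,

$$\|r_{m+1}\|_n^2\le\|r_m\|_n^2-\nu\hat q_m^2+2\nu\hat q_m\zeta_n\le\|r_m\|_n^2-\nu\hat q_m^2/2+2\zeta_n^2.$$

Summing over $\hat M\le m<m_n$ shows that $\|r_{m_n}\|_n^2$ and $\sum_{\hat M\le m<m_n}\hat q_m^2$ are $O_P(\lambda^{2\kappa})$. By the Cauchy–Schwarz inequality, $b_{m_n}=O_P(\lambda^{2\kappa-1})$. Hence $\tau^2b_{m_n}^2=o_P(\lambda^{2\kappa})$, and Lemma 4(iii) completes the proof. □

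6.4. *Overfitting in late iterations.* The lower bounds must exclude a recovery after the scores have reached the noise level. For this we add *decoy* predictors, supported on $\{Z=3\}$.

Assume (3.3) and put $d=\lfloor\frac12\log_2p\rfloor$. For large $n$, $\lambda/2\le\sqrt{d/n}\le\lambda$. Let $N$ be a power of two with $1/2<Nd\log^2(n)/n\le1$, and let $\chi_1,\ldots,\chi_N$ be the rows of a Hadamard matrix of order $N$. Let $W_1$ and $W_2$ be uniform on $\{1,\ldots,d\}$ and $\{1,\ldots,N\}$, independent of each other and of the variables in (6.3). The decoys are

$$z_{l,s}=\sqrt3\,\mathbb I_{[Z=3]}\,\chi_l(W_2)\,s(W_1),\qquad1\le l\le N,\quad s\in\{-1,1\}^d.$$

There are at most $n\sqrt p$ of them. Each of our two models also has at most $n^2$ *signal* predictors which, like $f$, vanish on $\{Z=3\}$. We take $A\ge3$ and repeat a decoy to reach exactly $p$ predictors. The errors are independent $\mathcal N(0,1)$. Since the supports are disjoint, steps on decoys do not change the scores of signal predictors, and conversely.

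Let $m_*\le\infty$ be the first iteration with $\hat q_{m_*}\le\lambda/10$.

LEMMA 5. *With probability tending to one, $\|\hat F^{(m)}-f\|^2\ge c/\log^2n$ for all sequences of step sizes and all finite $m\ge m_*$.*

PROOF. Let $\mathcal W$ be the $Nd$-dimensional space of variables $\mathbb I_{[Z=3]}u(W_1,W_2)$. Each of its $Nd$ cells has expected count at least $\log^2(n)/3$. By Chernoff's bound, with probability tending to one,

$$|\langle u,v\rangle_n-\langle u,v\rangle|\le o(1)\|u\|\|v\|\qquad\text{uniformly in }u,v\in\mathcal W.\tag{6.9}$$

Condition on such a design. Let $\bar\varepsilon$ be the empirical projection of $\varepsilon$ onto $\mathcal W$. Then $n\|\bar\varepsilon\|_n^2$ is $\chi^2_{Nd}$-distributed.

Choose $w=\sum_lz_{l,s_l}$ so as to maximize $\langle\varepsilon,w\rangle_n$ over $s_1,\ldots,s_N$. Every such sum has $\|w\|^2=N$, and $|\langle z,w\rangle|\le1$ for each decoy $z$. The maximum is a sum of absolute values of $Nd$ centered normal variables, each with variance $(1+o(1))/(nd)$. By the Gaussian Poincaré inequality, its variance is at most $2N/n$. So, with probability tending to one,

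$$\langle\varepsilon,w\rangle_n\ge N\lambda/3,\qquad\|\bar\varepsilon\|_n^2\le2N\lambda^2.$$

Let $G_m$ be the decoy part of $\hat F^{(m)}$. The norm $\|\bar\varepsilon-G_m\|_n$ is nonincreasing, so $\|G_m\|_n\le2\|\bar\varepsilon\|_n$. At $m_*$ we have $\langle\varepsilon-G_{m_*},w\rangle_n\le(1+o(1))N\lambda/10$. With (6.9), this gives $\langle G_{m_*},w\rangle\ge N\lambda/6$.

Hence the absolute increments of the decoy coefficients before $m_*$ add up to at least $N\lambda/6$. Each of these steps has score above $\lambda/10$. It therefore lowers $\|\bar\varepsilon-G_m\|_n^2$ by at least $\lambda/20$ times its absolute increment. Thus, for $m\ge m_*$,

$$2\|\bar\varepsilon\|_n\|G_m\|_n\ge\|\bar\varepsilon\|_n^2-\|\bar\varepsilon-G_m\|_n^2\ge N\lambda^2/120.$$

By (6.9), $\|\hat F^{(m)}-f\|^2\ge\|G_m\|^2\ge cN\lambda^2\ge c/\log^2n$. □

Under (3.3), $c/\log^2n$ eventually exceeds every positive power of $\lambda$. So it remains to treat $m\le m_*$. We write $\eta=\sqrt{\log(n)/n}$, and note that $\eta\le\lambda/\sqrt A$.

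6.5. *Proof of Theorem 2.* Apply Lemmas 1 and 3 with $\gamma/(1+\gamma)<2\kappa$. Let $M$ be the first index with $q_M\le\lambda/20$. Then $q_m\ge c\lambda$ for $m\le M$, $t_M\asymp\lambda^{-1/(1+\gamma)}$ and $M=o(n)$. Take $f=r_0$ and the signal predictors $g_+,g_-,g_0,\ldots,g_M$. This is a simple model.

Let $\mathcal H_m$ be the empirical projection onto $g_m$, and put

$$\Pi_m=(I-\nu\mathcal H_{m-1})\cdots(I-\nu\mathcal H_0).$$

This is a contraction which depends only on the design. With probability tending to one, for all $m\le M$ and all signal predictors $g$,

$$\big|\|g\|_n^2-1\big|+|\langle r_m,g\rangle_n-\langle r_m,g\rangle|+|\langle\Pi_m\varepsilon,g\rangle_n|\le C\eta,\qquad|\langle r_m,g_m\rangle_n-q_m|\le C\eta q_m.$$

These bounds follow from Lemma 3(iii), Hoeffding's inequality, the Gaussian tail bound given the design, and a union bound over $O(n^2)$ terms.

The differences $u_m=\Pi_mf-r_m$ satisfy $u_0=0$ and $u_{m+1}=(I-\nu\mathcal H_m)u_m+a_mg_m$, where

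$$|a_m|=\nu\big|q_m-\langle r_m,g_m\rangle_n/\|g_m\|_n^2\big|\le C\eta q_m.$$

Apply $((1-\nu)x+y)^2\le x^2+y^2/\nu$ to the component along $g_m$. This gives $\|u_{m+1}\|_n^2\le\|u_m\|_n^2+C\eta^2q_m^2$. As $\sum_mq_m^2<\infty$, we get $\|u_m\|_n\le C\eta$. Therefore, uniformly in $m\le M$ and $g$,

$$\langle\Pi_mY,g\rangle_n=\langle r_m,g\rangle+O(\eta).\tag{6.10}$$

Suppose that the signal steps so far have selected $g_0,\ldots,g_{m-1}$, in this order. Then the residual on $\{Z\ne3\}$ is $\Pi_mY$. We have $\eta\le Cq_m/\sqrt A$. So for large $A$, Lemma 3(i) and (6.10) show that $g_m$ has the strictly largest score among the signal predictors. For $m=M$ this score is below $\lambda/10$.

By induction, at any iteration up to $m_*$ the signal part of the fit $\hat F$ is $\sum_{i<m}(\nu q_i+O(\eta))g_i$ for some $m\le M$. Using Lemma 3(i) and $mq_m^2\le Ct_m^{-\gamma}$,

$$\langle f-\hat F,r_m\rangle\ge\|r_m\|^2-C\eta mq_m\ge(1-C/\sqrt A)\|r_m\|^2\ge\|r_m\|^2/2.$$

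Hence $\|f-\hat F\|^2\ge t_M^{-\gamma}/4\ge c\lambda^{\gamma/(1+\gamma)}$, which exceeds $\lambda^{2\kappa}$ for large $n$. □

6.6. *Proof of Theorem 3.* We view boosting as subgradient descent for the largest score (cf. [7]) and compare it with a continuous path. Use (6.3) with the smooth kernel (A.1), for which $\gamma=5$ and $L(K)\le5/2$. Let $0<\theta<1$ be a small constant and take $A\ge\theta^{-4}$; the constants $C$ below do not depend on $\theta$. Put

$$T=\lambda^{-1/11},\qquad b^2=\theta T^{-5},\qquad x^*(t)=bR(t),\qquad v^*(t)=-bR'(t).$$

Let $\mathcal V$ consist of $\pm x^*(1)$ and of $\pm v^*(s)$ for $s\in[1,T]\cap n^{-1}\mathbb Z$. All these variables are bounded by $Cb$. By (6.1),

$$\langle x^*(t),v\rangle\le\tfrac52b^2t^{-6}=\langle x^*(t),v^*(t)\rangle,\qquad v\in\mathcal V,\quad1\le t\le T.\tag{6.11}$$

The signal predictors are $g_v=v+(1-\|v\|^2)^{1/2}e_0$ for $v\in\mathcal V$, and $f=x^*(1)=(g_f-g_{-f})/2$. This is a simple model.

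We work on the event that all empirical inner products among $e_0$, $R(s)$ and $R'(s)$, $1\le s\le T$, and between these variables and $\varepsilon$, are within $C\eta$ of their means. By a union bound on the grid and (6.4), its probability tends to one.

*The recursion.* Fix any step sizes. Number the signal steps before $m_*$ by $0\le i<J$, where $J\le\infty$. Their scores satisfy $q_i>\lambda/10\ge\sqrt A\,\eta/10$. After $i$ signal steps, $f-\hat F=x_i+y_ie_0$ on $\{Z\ne3\}$, where

$$x_0=f,\qquad x_{i+1}=x_i-c_iv_i,\qquad v_i\in\mathcal V,\quad0<c_i\le2q_i.$$

Let $U_i=x_i+y_ie_0+\varepsilon$. Since $\mathcal V$ is symmetric, $\langle U_i,v_i\rangle_n\ge0$, and $v_i$ attains the maximum in

$$q_i=\max_{v\in\mathcal V}\frac{|\langle U_i,v\rangle_n|+(1-\|v\|^2)^{1/2}|\langle U_i,e_0\rangle_n|}{\|g_v\|_n}.$$

Here $\|v\|^2=O(b^2)$ and $\|g_v\|_n=(1+O(b^2))\|e_0\|_n$. It follows that

$$\langle x_i,v-v_i\rangle_n\le C(b^2q_i+\eta)\quad\text{for all }v\in\mathcal V,\qquad|y_i|\le Cq_i.\tag{6.12}$$

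Put $a_i=\|x_i+y_ie_0\|_n^2$. For large $A$, the errors $\varepsilon$ contribute at most $q_i/4$ to any signal score. Hence

$$a_i-a_{i+1}\ge c_iq_i/4,\qquad\sum_{i<J}c_iq_i\le4a_0\le Cb^2,\qquad q_i\le2\sqrt{a_i}\le Cb.\tag{6.13}$$

*Comparison with $x^*$.* Let $t_i=1+\sum_{l<i}c_l$, and let $x(t)$ interpolate $x(t_i)=x_i$ linearly. For $t_i<t<\min(t_{i+1},T)$,

$$\tfrac12\tfrac d{dt}\|x(t)-x^*(t)\|_n^2=\langle x(t),v^*(t)-v_i\rangle_n+\langle x^*(t),v_i-v^*(t)\rangle_n\le C(b^2q_i+\eta).$$

For the first term we used (6.12), the bound $\|x(t)-x_i\|_n\le Cbq_i$, and the fact that $v^*(t)$ is within $C/n$ of $\mathcal V$. For the second term we used (6.11). Integrating and applying (6.13),

$$\|x_i-x^*(t_i)\|_n^2\le C(b^4+\eta T)\le C\theta^2T^{-10}\qquad\text{whenever }t_i\le T.\tag{6.14}$$

We claim that $t_J\le T$. Otherwise the steps with $T/4\le t_i\le T/2$ have total length at least $T/5$. By (6.13), one of them has $q_i\le Cb^2/T$. For this $i$, (6.12) and (6.14) give $a_i\le C\theta T^{-10}$. But (6.13) also gives

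$$a_i\ge\tfrac14\sum_{i\le l<J}c_lq_l\ge\lambda T/80=T^{-10}/80,$$

a contradiction for small $\theta$.

So (6.14) holds at every iteration up to $m_*$. The variable $x_i$ is a combination of elements of $\mathcal V$ with total weight $t_i$. Since $\eta T^6\to0$, for small $\theta$ we obtain

$$\langle x_i,R(t_i)\rangle\ge bt_i^{-5}-Cb\eta t_i-C\theta T^{-5}t_i^{-5/2}\ge bt_i^{-5}/2.$$

As $\|R(t_i)\|^2=t_i^{-5}$, this yields $\|f-\hat F\|^2\ge\|x_i\|^2\ge b^2T^{-5}/4=\theta\lambda^{10/11}/4$. □

## APPENDIX

We prove Proposition 1, using the notation of Section 6.1.

**The bound $\gamma(0)\le5$.** Take $\gamma=5$ and

$$k(u)=\tfrac47\operatorname{sech}^2(7u/4)+\tfrac37\operatorname{sech}^4(7u/4).\tag{A.1}$$

This is a characteristic function because $\operatorname{sech}$ is one. It is a Schwartz function, so the kernel is smooth. Since $k(u)=O(e^{-7|u|/2})$, we have $\psi(0+)=0$. With $z=-\tanh(\frac74\log T)\in(-1,1)$, differentiation gives

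$$\psi'(T)=-P(z)/14,\qquad P(z)=35-120z^2-58z^3+69z^4+42z^5.$$

We need $|P|\le35$. First,

$$35-P(z)=z^2\{(1-z^2)(69+42z)+51+16z\}\ge0.$$

For $z\le0$, we have $35+P(z)\ge70-120z^2+69z^4>0$. For $z=1-y\in[0,1]$,

$$35+P(z)=3(1-12y+9y^2)^2+y^2(54+10y+36y^2-42y^3)\ge0.$$

Thus $L(K)\le5/2$, as required.

**The bound $\gamma(0)>4$.** Otherwise there is a kernel with $L(K)\le h\le2$. Write $k(u)=\mathbb E\cos(Vu)$. From $\psi(T)\ge1-h(T-1)$ for $T\ge1$ we get $k(u)\ge1-h(h+1)u^2/2+O(u^3)$ as $u\downarrow0$. By Fatou's lemma, $\mathbb EV^2\le h(h+1)$. Moreover,

$$\Delta(u)=he^{-(h+1)u}-k(u)=e^{-hu}\{he^{-u}-\psi(e^{-u})\}$$

is nonnegative and nonincreasing.

The function $\arccos^2(1-y)/y$ has a power series with nonnegative coefficients, so it is convex on $(0,2]$. Its tangent at $y=1$ yields

$$\phi^2\ge(\tfrac\pi2+\tfrac{\pi^2}8)-\pi\cos\phi+(\tfrac\pi2-\tfrac{\pi^2}8)\cos2\phi$$

for $|\phi|\le\pi$, and hence for all real $\phi$. Put $\phi=Vu$ with $u=5/(4(h+1))$ and take expectations. Since $\Delta(u)\ge\Delta(2u)\ge0$,

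$$\frac{25h}{16(h+1)}\ge\tfrac\pi2+\tfrac{\pi^2}8-h\{\pi e^{-5/4}-(\tfrac\pi2-\tfrac{\pi^2}8)e^{-5/2}\}\ge2.804-0.873h.$$

For $h\le2$ the left side is below $1.042$ and the right side is at least $1.058$. This contradiction proves (iii).

**Continuity and monotonicity.** The function $\gamma(\cdot)$ is nonincreasing by definition, and it is lower semicontinuous by Section 6.1. It is upper semicontinuous at $\nu>0$ by Lemma 1, and at $0$ by monotonicity.

For $K\in\mathcal K_\gamma$ and $L=L(K)$, (6.2) gives $|\psi(T)|\le LT^{-\gamma-1}$ and $|\psi'(T)|\le(1+\gamma)LT^{-\gamma-2}$. So for small $\delta>0$, the kernel $(st)^\delta K(s,t)\in\mathcal K_{\gamma-2\delta}$ has Lipschitz constant at most $L\{(1+\gamma)^\delta+\delta\}$. Apply this to an optimal kernel for $\nu$. It shows that $\gamma(\nu')<\gamma(\nu)$ whenever $\nu'>\nu$, which proves (i).

**Comparison with Sil'nichenko's exponent.** Let $u_*=\log(1+\gamma)/(2+\gamma)$ and $T_*=e^{u_*}$. As a function of $\gamma$, $u_*$ is unimodal, with a maximum below $0.279$ near $\gamma=2.59$. We have $\Phi(\gamma)=\gamma\min_{T\ge1}(T-1+T^{-\gamma-1})$, and the minimum is attained at $T_*$. Therefore

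$$\Phi'(\gamma)=T_*-1+T_*^{-\gamma-1}(1-\gamma u_*)>0\qquad\text{on }(0,3.2].$$

Direct evaluation gives $\Phi(1)<1$, $\Phi(1.54)>5/4$, $\Phi(1.65)<4/3$ and $\Phi(3.2)>2$. In particular $\gamma_S(\nu)$ is well defined.

Let $K\in\mathcal K_\gamma$ with $L(K)\le L=\gamma/(2-\nu)$. By (6.1) and (6.2),

$$1-L(T_*-1)\le\psi(T_*)=T_*^{-\gamma}\psi(1/T_*)\le LT_*^{-\gamma-1}.$$

This is a continuous form of the argument of [11, 17]. It gives $\Phi(\gamma)\ge2-\nu$, so $\gamma(\nu)\ge\gamma_S(\nu)$.

Now let $\gamma=\gamma_S(\nu)$. Then both inequalities are equalities. This forces $\psi$ to have slope $L$ on $(0,1/T_*]$ and slope $-L$ on $[1,T_*]$, that is,

$$k(u)=\begin{cases}(1+L)e^{h|u|}-Le^{(h+1)|u|},&|u|\le u_*,\\ Le^{-(h+1)|u|},&|u|\ge u_*.\end{cases}\tag{A.2}$$

Conversely, the function $\psi$ defined by (A.2) is $L$-Lipschitz. Indeed, $\psi'$ decreases from $L$ to $-(1-\nu)L$ on $(1/T_*,1)$, and it increases from $-L$ to $0$ on $(T_*,\infty)$. So $\gamma(\nu)=\gamma_S(\nu)$ exactly when (A.2) has a nonnegative Fourier transform.

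The function (A.2) is continuously differentiable away from $0$, and $k'(0+)=-\nu L/2$. As distributions,

$$(h+1)^2k-k''=\nu L\,\delta_0+(1+L)(1+\gamma)e^{h|u|}\mathbb I_{[|u|<u_*]}.$$

With $a=hu_*$, nonnegativity of the Fourier transform is thus equivalent to

$$E:=\sup_\phi\Big\{-\int_0^1e^{ax}\cos(\phi x)\,dx\Big\}\le Q:=\frac{\nu\gamma}{2u_*(1+\gamma)(2-\nu+\gamma)}.$$

In the estimates below we use that $\gamma/((1+\gamma)(c+\gamma))$ is unimodal with maximum at $\sqrt c$.

If $\nu\ge3/4$, then $1\le\gamma\le1.54$, $u_*\le0.264$ and $a\le0.204$, so $Q>0.308$. Since $\sin(\phi)/\phi\ge-0.22$ and $\int_0^1|e^{ax}-e^{a/2}|\,dx=(e^{a/2}-1)^2/a$,

$$E\le0.22e^{a/2}+(e^{a/2}-1)^2/a<0.301<Q.$$

If $\nu\le2/3$, then $1.65\le\gamma\le3.2$, $u_*\ge0.267$ and $0.22\le a\le0.45$, so $Q<0.261$. The choice $\phi=3\pi/2$ gives

$$E\ge(\phi e^a+a)/(a^2+\phi^2)>0.27>Q.$$

This proves (ii). □
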